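\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\W}{\mathbf W}
\newcommand{\bu}{\mathbf u}
\newcommand{\bz}{\mathbf z}
\newcommand{\bF}{\mathbf F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fD}{\mathfrak D}
\newcommand{\sa}{\mathsf a}
\newcommand{\tW}{\widetilde W}
\newcommand{\tV}{\widetilde V}
\newcommand{\p}{\partial}
\newcommand{\la}{\lessapprox}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[2D gravity waves with square integrable slope]{Global solutions for the 2D gravity water waves system with square integrable slope and optimal weight}
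\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and $t^{-1/2}$ decay for the 2D gravity water waves system of infinite depth. The data are small and smooth. At low frequencies we only ask that the slope be in $L^2$ and the velocity in $\dot H^{1/2}$, so the interface may grow almost like $|x|^{1/2}$. The localization we assume corresponds to the weight $|x|^\theta$, for any $\theta>1/2$. Earlier results need the weight $|x|$ and at least half a derivative more at low frequencies. Both exponents are optimal for the decay estimate that we prove.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The gravity water waves system}
A two dimensional ideal fluid of infinite depth moves irrotationally under unit gravity, with constant pressure on its free surface. We use the holomorphic coordinates of \cite{HIT}. The surface is parametrized by $\alpha\mapsto\alpha+W(t,\alpha)$, the boundary value of a conformal map from the lower half plane onto the fluid. The complex conjugate of the velocity on the surface is $R(t,\alpha)$. Both functions are \emph{holomorphic}, that is, their spectra lie in $(-\infty,0]$. The projection onto such functions is
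\[
Pf(\alpha)=\frac12f(\alpha)+\frac1{2\pi i}\,\mathrm{p.v.}\!\int\frac{f(\beta)}{\alpha-\beta}\,d\beta,\qquad \bar P=I-P .
\]
With $\W=W_\alpha$, $Y=\W/(1+\W)$ and $D_t=\p_t+b\p_\alpha$, the equations are
\begin{equation}\label{ww}
D_tW=\bar R-b,\qquad D_tR=i\,\frac{\W-a}{1+\W},
\end{equation}
where
\[
b=2\Re\big(R-[P,R]\bar Y\big),\qquad a=\frac1{2\pi}\int\frac{|R(\alpha)-R(\beta)|^2}{(\alpha-\beta)^2}\,d\beta .
\]
Differentiating the first equation in $\alpha$ gives a closed system for $(\W,R)$, which makes sense for $R\in\dot H^{1/2}$. It is invariant under the scaling
\begin{equation}\label{scaling}
(W,R)^s(t,\alpha)=(e^{2s}W,\,e^sR)(e^{-s}t,e^{-2s}\alpha).
\end{equation}

\subsection{Previous results}
Local well-posedness for large data is due to Wu \cite{Wu97}. Hunter--Ifrim--Tataru \cite{HIT} and Ai--Ifrim--Tataru \cite{AIT1} later proved it at low regularity, for data with $\W\in L^2$ and $R\in\dot H^{1/2}$ at low frequencies.

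For small localized data, Wu \cite{Wu09} obtained almost global solutions. Global solutions were constructed by Ionescu--Pusateri \cite{IP} and Alazard--Delort \cite{AD}, and then by Ifrim--Tataru \cite{IT}. These have finite energy. X.~Wang \cite{Wang} constructed the first global solutions of infinite energy. His low frequency assumption was relaxed by Ai--Ifrim--Tataru \cite{AIT2}, who also lowered the regularity, and further by Su--S.~Wang \cite{SW}, who also bounded the top order energy uniformly in time.

In three dimensions, Zheng \cite{Zheng} treated fractional weights, and Ifrim--Pineau--Tataru \cite{IPT} removed localization altogether. The two dimensional problem has the decay rate of the one dimensional cubic Schr\"odinger equation, for which Hayashi--Naumkin \cite{HN} showed that any weight $|x|^\theta$ with $\theta>1/2$ is enough.

\subsection{Conditions at spatial infinity}
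Let $h$ be the height of the surface, $\psi$ the velocity potential on it, and $u=h+i|D|^{1/2}\psi$. The results above assume that $u$ and $x\p_xu$ are small in $\dot H^p$, and in some higher norms. Thus they use one full power of $x$. The exponent $p$ is $0$ for finite energy, $1/5$ in \cite{Wang}, $1/4$ in \cite{AIT2} and $1/2$ in \cite{SW}. In all these cases power-like tails of the interface must tend to zero.

To first order, $\|u\|_{\dot H^1}$ is comparable to $\|\W\|_{L^2}+\|R\|_{\dot H^{1/2}}$. So the local theory of \cite{HIT,AIT1} works at the level $p=1$. We show that global existence holds at this same level, and with little more than half of the weight.

\subsection{The main result}
Let
\[
\|(\W,R)\|_{\cH^N}=\|\W\|_{H^N}+\||D|^{1/2}R\|_{H^N}.
\]
For data $\bz=(W_0,R_0)$ we write $\|\bz\|_{\cH^N}$ for the norm of $(\W_0,R_0)$, and we put
\begin{equation}\label{norm}
\|\bz\|_{\mathcal W}=\|\bz\|_{\cH^N}+\sup_{0<s\le1}s^{-\theta}\|\bz^s-\bz\|_{\cH^0}.
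\end{equation}
For $\theta=1$ this norm is equivalent to $\|\bz\|_{\cH^N}+\|\alpha\p_\alpha(\W_0,R_0)\|_{\cH^0}$. For $\theta<1$ the last term is a Besov version of the weighted norm with $|\alpha|^\theta|D|^\theta$ in place of $\alpha\p_\alpha$. With $[f]_\sigma$ the H\"older seminorm of order $\sigma$, let
\[
\|(W,R)\|_X=[W]_{3/4}+[R]_{1/4}+\|\W\|_{C^{k-1}}+\|R_\alpha\|_{C^{k-3/2}} .
\]

\begin{theorem}\label{main}
Let $1/2<\theta\le1$, let $k>2$ with $2k\notin\mathbb Z$, and let $N$ be an integer with
\begin{equation}\label{N}
(N+1)\Big(1-\frac1{2\theta}\Big)>k+\frac14 .
\end{equation}
There is $\eps_0>0$ with the following property. If $(\W_0,R_0)$ is holomorphic and $\|\bz\|_{\mathcal W}\le\eps\le\eps_0$, then the system \eqref{ww} for $(\W,R)$ has a global solution with this data, and for all $t\ge0$,
\begin{align}
\|(\W,R)(t)\|_{\cH^N}&\lesssim\eps(1+t)^{C\eps^2},\label{growth}\\
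\|(W,R)(t)\|_X&\lesssim\eps(1+t)^{-1/2}.\label{decay}
\end{align}
\end{theorem}

Neither exponent can be improved in \eqref{decay}.

\begin{proposition}\label{optimal}
For every $N$, the estimate \eqref{decay} is false if $0<\theta\le1/2$. It is also false, for every $\theta\in(0,1]$, if the norm \eqref{norm} is only imposed on $|D|^\sigma\bz$ for some $\sigma>0$, that is, if $p>1$.
\end{proposition}

\begin{remark}
The theorem applies to $W_0=\eps(\alpha-i)^{\sigma_1}$, $R_0=\eps(\alpha-i)^{-\sigma_2}$ for all $\sigma_1<1/2$ and $\sigma_2>0$. The level $p=1/2$ requires $\sigma_1<0$ and $\sigma_2>1/2$ for nontrivial tails. It also applies to $\W_0=\eps e^{-i\alpha}(\alpha-i)^{-\sigma}$ for all $\sigma>1$, whereas the weight $|x|$ requires $\sigma>3/2$. For $\theta=1$ one can take $N=4$. The choice $\theta=1$, $N=7$ corresponds to the regularity in \cite{Wang}, and allows $k$ up to $15/4$.
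\end{remark}

\begin{remark}
Some questions remain. The scaling critical level is $p=3/2$. Above it a rescaling makes any smooth localized datum small without changing its slope. We do not know whether global existence, with a weaker decay estimate, holds for $1<p\le3/2$. We assume more regularity at high frequencies than \cite{AIT2}. Finally, our proof shows that the modulus of the Fourier profile of a regular solution converges at a polynomial rate, see \eqref{cauchy}, but we do not identify the phase.
\end{remark}

\subsection{Main difficulties and main ideas of the proof}

\subsubsection{The weight}
When $\theta<1$ the scaling vector field cannot be applied to the solution. We compare the solution with its rescalings \eqref{scaling} instead. A Lipschitz estimate for the flow propagates the bound $s^\theta$ in \eqref{norm}, with a small loss in time. This localizes the linear profile. As in \cite{AIT2}, we obtain the Lipschitz estimate by working with a family of solutions and integrating a bound for the linearized equation.

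\subsubsection{The low frequencies}
The linearized estimate of \cite{AIT1} holds at the level $p=1/4$, and we need one at the level $p=1$. A long wave of that size displaces the short waves by a large amount. Most of this displacement disappears in the coordinate introduced by Wu \cite{Wu09}. What remains is the Stokes drift, and its variation does not decay fast enough to be an error term. However, the drift is the flux of a quadratic density, which is integrable exactly at the level $p=1$. A primitive of this density gives a bounded displacement that cancels the bad term. A similar use of primitives underlies interaction Morawetz identities \cite{PV}.

In this way we build an approximate solution of the linearized equation for the low frequency part of the data. The remainder is estimated by \cite{AIT1}. Since the approximate solution is smooth, no modified energy has to be constructed.

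\subsubsection{The sharp decay}
The losses in time matter only for frequencies close to $1$. There we bound the Fourier transform of the profile, as in \cite{IP,Wang}. We evaluate the cubic terms on local plane waves and find that they drop out of the $L^2$ identity, as Su--Wang \cite{SW} observed for the weight $|x|$. We apply this to the mass in a short frequency interval. The profile is H\"older continuous in frequency because $\theta>1/2$, so this mass controls its pointwise values.

\subsection{Outline}
Section \ref{s2} derives the equation in Wu's coordinate and reduces the theorem to two propositions. They are proved in Sections \ref{s3} and \ref{s4}. Appendix \ref{sA} contains the multilinear estimates. Appendix \ref{sB} passes from regular to general data and proves Proposition \ref{optimal}.

\section{Preliminaries}\label{s2}

\subsection{Notations and basic estimates}
Put $T=1+t$, $\Lambda=|D|^{1/2}$ and $\|\cdot\|_r=\|\cdot\|_{L^r}$. For dyadic $\lambda$, the Littlewood--Paley projection $P_\lambda$ has symbol $\psi_\lambda$ supported in $\lambda/2\le|\xi|\le2\lambda$. The symbol of $\widetilde P_\lambda$ equals $1$ there and is supported in $\lambda/4\le|\xi|\le4\lambda$. The symbol of $P_{\le\mu}$ equals $1$ for $|\xi|\le\mu$ and vanishes for $|\xi|\ge2\mu$.

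We fix a small $\eta>0$ depending on $\theta,k,N$, and then take $\eps_0$ small depending on $\eta$. We write $x\la y$ for $x\lesssim T^{C\eta}y$, where $C$ is independent of $\eta$. In particular $\log(2T)\la1$. Positive exponents called $c,c_1,c_2,\dots$ depend only on $\theta$ and $k$, and $\eta$ is small compared with them. Set
\[
\eps_1=\eps^{3/4},\qquad d=\eps_1T^{-1/2}.
\]
Note that \eqref{N} implies $N>2k-1/2$, hence $N\ge4$.

If $(w,\varrho)$ is a variation of $(W,R)$ at fixed $\alpha$, the good linearized unknown of \cite{HIT} is $(w,r)$, where
\begin{equation}\label{r}
r_\alpha=(1+\W)\varrho-R_\alpha w .
\end{equation}
We use the following known results, in which
\begin{gather*}
A_0=\|\W\|_\infty+\|Y\|_\infty+\|\Lambda R\|_{L^\infty\cap\dot B^0_{\infty,2}},\qquad
A^\sharp=\||D|^{1/4}\W\|_4+\||D|^{3/4}R\|_4,\\
A_{1/4}=\|\W\|_{\dot B^{1/4}_{\infty,2}}+\|R\|_{\dot B^{3/4}_{\infty,2}} .
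\end{gather*}

\begin{theorem}\label{known}
\textup{(i) \cite[Theorem 1]{HIT}} The system for $(\W,R)$ is locally well-posed in $\cH^n$, $n\ge1$, for data with $\|\W\|_\infty<1/2$. The solution can be continued as long as $\|\W\|_\infty\le1/2$ and the $\cH^1$ norm stays bounded.

\textup{(ii) \cite{AIT1}, \cite[Theorems 4, 5]{AIT2}} Suppose that $A_0+A^\sharp$ is small on $[t',t]$, and let $\mathcal G=\exp\big(C\int_{t'}^tA_{1/4}^2\big)$. Then $\|(\W,R)(t)\|_{\cH^N}\lesssim\mathcal G\|(\W,R)(t')\|_{\cH^N}$. Moreover, the linearized equation for $(w,r)$ is well-posed in $\dot H^{1/4}\times\dot H^{3/4}$, and its solution operator from $t'$ to $t$ has norm $O(\mathcal G)$.
\end{theorem}

As usual, these estimates imply that data $(W_0,R_0)\in H^\infty$ give solutions in $H^\infty$ that depend smoothly on parameters.

The next lemma turns regularity under dilations into localization.

\begin{lemma}\label{loc}
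Let $g\in L^2$ and $\rho_0\in[1,\infty]$. Suppose that
\[
\|\widetilde P_\lambda g\|_2\le M,\qquad\|\widetilde P_\lambda(g(e^{-2s}\cdot)-g)\|_2\le M(s^\theta+\rho_0^{-1})\quad(0\le s\le1/2).
\]
Then $\|P_\lambda g\|_{L^2(|x|\ge\rho/\lambda)}\lesssim M\rho^{-\theta}$ for $1\le\rho\le\rho_0$, and
\[
\|P_\lambda g\|_{L^1(|x|\le\rho_0/\lambda)}+\||x|^{1/2}P_\lambda g\|_{L^2(|x|\le\rho_0/\lambda)}\lesssim\lambda^{-1/2}M^{\frac1{2\theta}}\|P_\lambda g\|_2^{1-\frac1{2\theta}} .
\]
The same holds with $\psi_\lambda$ multiplied by a power of $|\xi|/\lambda$.
\end{lemma}

\begin{proof}
Let $g^*$ be the average of $g(e^{-2s}\cdot)$ over $0\le s\le1/(2\rho)$. Then $\|P_\lambda(g-g^*)\|_2\lesssim M\rho^{-\theta}$. Also $x\p_xg^*=\rho\,(g-g(e^{-1/\rho}\cdot))$, so Plancherel's theorem gives $\|\lambda xP_\lambda g^*\|_2\lesssim M\rho^{1-\theta}$. This proves the first claim. The second follows by summing $(\rho/\lambda)^{1/2}\min(M\rho^{-\theta},\|P_\lambda g\|_2)$ over dyadic $\rho$, since $\theta>1/2$.
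\end{proof}

Finally, let
\[
\sa(f,g)=\frac1{2\pi}\int\frac{(f(\alpha)-f(\beta))\,\overline{(g(\alpha)-g(\beta))}}{(\alpha-\beta)^2}\,d\beta,
\]
so that $a=\sa(R,R)$. We have $2\sa(f,g)=\bar g|D|f+f|D|\bar g-|D|(f\bar g)$. For holomorphic $f,g$ this gives
\begin{equation}\label{aid}
\sa(f,g)=i\bar P[f_\alpha\bar g]-iP[f\bar g_\alpha],\qquad P[f\bar g_\alpha]=iP\sa(f,g).
\end{equation}

\subsection{The good substitution variables}
Let $(W,R)$ be a solution in $H^\infty$ with $\W$ small. Following Wu \cite{Wu09}, put
\[
\kappa=\alpha+2\Re W .
\]
From now on functions are regarded as functions of $(t,\kappa)$, and a prime denotes $\p_\kappa$. Norms and Fourier multipliers refer to $\kappa$ unless stated otherwise. The operators $P$, $\p_\alpha$ and $\sa$ keep their meaning. Let $\Pi$ be the projection onto negative frequencies in $\kappa$, and put $\bar\Pi=I-\Pi$ and $E=P-\Pi$. We have
\[
\alpha'=1-2\Re W',\qquad Y=\frac{W'}{1-\bar W'},\qquad D_t=\p_t+B\p_\kappa,\qquad B=2\Re P[R\bar Y].
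\]
The last two identities follow from $D_t\kappa=2\Re R-b$. The function $B$ is the drift mentioned in the introduction. Define
\begin{gather*}
V=D_tW=B-R,\qquad A=(1+a)(1-|Y|^2),\qquad\bu=(\tW,\tV)=(\Pi W,\Pi V),\\
\Gamma=\frac1{2\pi i}\int\frac{(R(\alpha)-R(\beta))^2\,\bar Y(\beta)-2|R(\alpha)-R(\beta)|^2\,Y(\beta)}{(\alpha-\beta)^2}\,d\beta,\qquad\Gamma_1=(1-\bar Y)\Gamma .
\end{gather*}
The following is a version of Wu's cubic equation.

\begin{lemma}\label{cubic}
With $L(g_1,g_2)=(g_2,-ig_1')$, we have
\begin{equation}\label{eq}
\p_t\bu=L\bu+\bF,\qquad\bF=\big(-\Pi(BW'),\ G-\Pi(BV')\big),
\end{equation}
where
\begin{equation}\label{G}
G=\Pi\big[\Gamma_1+2iE(\Im\Gamma_1+1-A)-i(A-1)W'\big].
\end{equation}
\end{lemma}

\begin{proof}
The second equation in \eqref{ww} reads $D_tR=i-iA(1-W')$. Hence
\[
D_tV+iW'=\mathcal N-i(A-1)W',\qquad\mathcal N=D_tB+i(A-1).
\]
Let $\mathsf f=\bar P[R\bar Y-\bar RY]$. Then $B=R\bar Y-\mathsf f$ and $b=R(1-\bar Y)+\bar R+\mathsf f$. From \eqref{ww},
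\[
D_tR=i(1+a)Y-ia,\qquad D_t\bar Y=(1-\bar Y)\big((1-\bar Y)R_\alpha-b_\alpha\big)=(1-\bar Y)(R\bar Y_\alpha-\bar R_\alpha-\mathsf f_\alpha).
\]
Also $PD_t\mathsf f=P[(1-\bar Y)R\mathsf f_\alpha]$. Therefore
\[
P\mathcal N=P\big[(1-\bar Y)(ia-R\bar R_\alpha+R^2\bar Y_\alpha-2R\mathsf f_\alpha)\big].
\]
Since $P[(1-\bar Y)\bar Pf]=0$, the second factor may be replaced by its holomorphic part. Its first two terms then cancel by \eqref{aid}. Let $\mathcal T(f,g)=[[\p_\alpha P,f],g]$, whose kernel is
\[
-\frac1{2\pi i}\,\frac{(f(\alpha)-f(\beta))(g(\alpha)-g(\beta))}{(\alpha-\beta)^2}.
\]
Expanding the commutators gives
\[
P\big[R^2\bar Y_\alpha-2R\,\p_\alpha\bar P(R\bar Y)\big]=-\mathcal T(R,R)\bar Y,\qquad P\big[R\,\p_\alpha\bar P(\bar RY)\big]=P\,\mathcal T(R,\bar R)Y .
\]
Thus $P\mathcal N=P\Gamma_1$. As $B$ and $A$ are real, $\bar{\mathcal N}=\mathcal N-2i(A-1)$, and so $\bar P\mathcal N=\bar P[\bar\Gamma_1+2i(A-1)]$. Now apply $\Pi$, using $\Pi P=\Pi+\Pi E$ and $\Pi\bar P=-\Pi E$.
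\end{proof}

We diagonalize \eqref{eq} and define the profiles $f_\pm$ by
\begin{equation}\label{U}
U_\pm=|D|\tW\pm i\Lambda\tV=e^{\mp it\Lambda}f_\pm,\qquad(\p_t\pm i\Lambda)U_\pm=|D|\bF_1\pm i\Lambda\bF_2 .
\end{equation}

\subsection{The bootstrap assumption and proof of the main theorem}
Call $\bz=(W_0,R_0)$ \emph{regular} if $\widehat W_0,\widehat R_0\in C_c^\infty(-\infty,0)$ and $W_0(0)=0$. Let $\mathcal B$ be the convex set of regular data with $\|\bz\|_{\mathcal W}\le\eps$. Our bootstrap assumption is that \emph{every} solution with data in $\mathcal B$ exists on $[0,t^*]$ and satisfies
\begin{equation}\label{boot}
\|(W,R)(t)\|_X\le d,\qquad\|(\W,R)(t)\|_{\cH^N}\le\eps_1T^\eta .
\end{equation}
Computing the $X$ norm in $\kappa$ instead of $\alpha$ only changes it by a constant factor. With $C$ large enough, put
\[
\ell_\lambda=1+(\lambda^{1/2}+\lambda)T^{C\eta},\qquad\tau=t\lambda^{1/2}.
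\]

\begin{proposition}\label{p1}
Under \eqref{boot} we have $\|(\W,R)\|_{\cH^N}\lesssim\eps T^{C\eps_1^2}$ and
\begin{equation}\label{f1}
\|P_\lambda f_\pm\|_2\lesssim\eps\ell_\lambda,\qquad\|P_\lambda f_\pm\|_2\la\eps\lambda^{-N}.
\end{equation}
If $\tau\ge1$ and $0\le s\le1/2$, then
\begin{equation}\label{f2}
\|\widetilde P_\lambda(f_\pm(t,e^{-2s}\cdot)-f_\pm(t))\|_2\lesssim\eps\ell_\lambda(s^\theta+\tau^{-1}).
\end{equation}
\end{proposition}

\begin{proposition}\label{p2}
Under \eqref{boot} we have $\|(W,R)(t)\|_X\lesssim\eps T^{-1/2}$ on $[0,t^*]$.
\end{proposition}

These improve \eqref{boot}. To continue past $t^*$, use Theorem \ref{known}. The solutions extend for a time independent of $\bz\in\mathcal B$, with a uniform $\cH^N$ bound. By the equations, $\p_t(W',R)$ is then uniformly bounded in $\cH^0$. Interpolation shows that the $X$ norm, computed in $\kappa$, is equicontinuous in time. Hence \eqref{boot} persists, and by the same argument it holds for a short initial time. So it holds for all time, and \eqref{decay} follows for regular data. Theorem \ref{known}(ii) then gives \eqref{growth}. The constants depend only on $\theta,k,N$, and Appendix \ref{sB} extends the result to general data.

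\section{Energy estimate}\label{s3}
We assume \eqref{boot} throughout. Then $A_0+A_{1/4}\lesssim d$, and by interpolation $A^\sharp\la(d\eps_1)^{1/2}$, which is small. So Theorem \ref{known}(ii) applies with $\mathcal G\le T^{C\eps_1^2}\le T^\eta$. This proves the first claim of Proposition \ref{p1}. We also have $\|P[R\bar Y]\|_{\dot H^\sigma}\lesssim\|R\|_{\dot H^\sigma}\|Y\|_\infty$ for $\sigma>0$, because the factor $R$ carries the highest frequency. The standard composition estimates now give, in the variable $\kappa$,
\begin{equation}\label{HN}
\|W'\|_{H^N}+\|\Lambda R\|_{H^N}+\|\Lambda V\|_{H^N}\la\eps .
\end{equation}
This contains the second bound in \eqref{f1}.

\subsection{The normal form and its linearization}
A \emph{variation} is a pair $\zeta=(w,\varrho)$ of holomorphic functions in $H^\infty$. If $f$ is a quantity determined by $(W,R)$, let $\dot f$ be its derivative in the direction $\zeta$ at fixed $\kappa$. It equals the derivative at fixed $\alpha$ minus $2f'\Re w$. In particular,
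\begin{equation}\label{dot}
\dot W=w-2W'\Re w,\qquad\dot R=\varrho-2R'\Re w .
\end{equation}
Put $\|\zeta\|_*=\|\dot W'\|_{H^1}+\|\dot R\|_{\dot H^{1/2}\cap\dot H^1}$. We write $f\in\cO^n$ if
\[
\|f\|_\infty\la d^n,\qquad\|f\|_2\la\eps_1d^{n-1},\qquad\|\dot f\|_2\la d^{n-1}\|\zeta\|_*\quad\text{for all }\zeta .
\]
For $\zeta=(\W,R_\alpha)$ we have $\dot f=f'$ and $\|\zeta\|_*\la\eps_1$. So $f\in\cO^n$ also implies $\|f'\|_2\la\eps_1d^{n-1}$. The next two lemmas are proved in Appendix \ref{sA}.

\begin{lemma}\label{sizes}
\textup{(a)} $\cO^n\cdot\cO^m\subset\cO^{n+m}$. For $n\le4$, the operators $\Pi$ and $P$ preserve $\cO^n$, and $E\cO^n\subset\cO^{n+1}$.

\textup{(b)} $W',W'',R'\in\cO^1$; \ $A-1,\ \sa(R,Y),\ B',\ \bar\Pi W',\ \bar\Pi W'',\ R'+\tV'\in\cO^2$; \ $\Gamma,G\in\cO^3$.

\textup{(c)} $\|B\|_\infty\la d^2$, \ $\|R+\tV\|_\infty\la\eps_1d$, \ and $\|\dot B\|_2+\|(R+\tV)^{\displaystyle\cdot}\|_2\la\eps_1\|\zeta\|_*$.
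\end{lemma}

For pairs $f,g$ in the range of $\Pi$, define
\[
\|g\|_*=\|g_1'\|_{H^1}+\|g_2\|_{\dot H^{1/2}\cap\dot H^1},\qquad\beta(f,g)=-2\Re\Pi\big[f_2\bar g_1'+g_2\bar f_1'\big].
\]
The form $\beta(\bu,g)$ is the leading part of $\dot B$.

\begin{lemma}\label{lin}
The real linear map $\cM\zeta=\dot\bu$ is a bijection from the variations onto $\Pi(H^\infty\times H^\infty)$. For $g=\cM\zeta$ put $Kg=\dot\bF$. Then, with $r$ as in \eqref{r} and $(w,r)$ measured in the variable $\alpha$,
\begin{gather}
\|(w,r)\|_{\dot H^{1/4}\times\dot H^{3/4}}\la\|g\|_{H^1\times L^2}+\|g_2\|_{\dot H^{-1/4}},\qquad\|g_1\|_{\dot H^{1/4}}\la\|w\|_{\dot H^{1/4}},\label{conv}\\
\|Kg+\Pi(\beta(\bu,g)\bu')\|_{H^1\times L^2}\la d^2\|g\|_*,\qquad\|Kg\|_{H^1\times L^2}\la d^2\|g\|_{H^2\times H^1}.\label{K}
\end{gather}
\end{lemma}

Lemma \ref{sizes} bounds $\bF$ in $L^2$, and $\bF'=K\bu'$. Hence
\begin{equation}\label{F}
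\|\bF\|_{H^2\times H^1}\la\eps_1d^2,\qquad\|\p_tP_\lambda f_\pm\|_2\la\eps(\lambda^{1/2}+\lambda)T^{-1}.
\end{equation}
Integration in time gives the first bound in \eqref{f1}.

Write \eqref{ww} as $\p_t(W,R)=\mathcal V(W,R)$ at fixed $\alpha$, and let $\mathcal L=D\mathcal V$ be the linearized generator. The identity \eqref{eq} holds at every state, so it can be differentiated with respect to the state. For any time dependent variation $\zeta$, this gives
\begin{equation}\label{chain}
(\p_t-L-K)\cM\zeta=\cM(\p_t-\mathcal L)\zeta .
\end{equation}

\subsection{Estimate of the variations}

\begin{proposition}\label{lip}
Consider a line segment of data in $\mathcal B$, with tangent vector $(w_0,\varrho_0)$. Let $\zeta(t)$ be the derivative of the solution along it, and let $n=\|(w_{0,\alpha},\varrho_0)\|_{\cH^0}$. Then
\[
\|\widetilde P_\lambda|D|(\cM\zeta)_1\|_2\lesssim\ell_\lambda n .
\]
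\end{proposition}

\begin{proof}
\emph{Step 1: the drift correction.} Let $\|g\|_\cE=\|g_1'\|_2+\|g_2\|_{\dot H^{1/2}}$. Let $\sa_0$ be the form $\sa$ computed in the variable $\kappa$, and put $\fD f=\sa_0(f,f)^{1/2}$, so that $\|\fD f\|_2\approx\|f\|_{\dot H^{1/2}}$. For $f,g$ in the range of $\Pi$, define
\[
e(f,g)=2\Re\big(f_1'\bar g_1'+\sa_0(f_2,g_2)\big),\qquad\Xi(f,g)(\kappa)=-\int_{-\infty}^\kappa e(f,g).
\]
By \eqref{aid}, $\sa_0(f_2,f_2)=2\Re(-i\Pi[f_2\bar f_2'])$. Hence, if $\p_tf=Lf$,
\[
\p_t\big(|f_1'|^2+\sa_0(f_2,f_2)\big)=2\Re\big(f_2'\bar f_1'+\Pi[f_2\bar f_1''-f_1'\bar f_2']\big)=2\Re\big(\Pi[f_2\bar f_1']\big)'.
\]
Polarizing and integrating, we obtain the key identity
\begin{equation}\label{law}
\Xi(Lf,g)+\Xi(f,Lg)=\beta(f,g).
\end{equation}

Let $v$ have spectrum in $[-2,0]$. Then $\|v\|_*+\|v_1'\|_\infty+\|\fD v_2\|_\infty\lesssim\|v\|_\cE$ by Bernstein's inequality. Since $|e(f,v)|\lesssim|f_1'||v_1'|+\fD f_2\,\fD v_2$, we get
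\begin{equation}\label{Xi}
\|\Xi(f,v)\|_\infty+\|\Xi(f,v)'\|_2\lesssim\|f\|_\cE\|v\|_\cE .
\end{equation}
Write $\Xi=\Xi(\bu,v)$. Lemma \ref{sizes} gives $\|\tW'\|_\infty+\|\fD\tV\|_\infty\la d$, see \eqref{Du}, so that $\|\Xi'\|_2\la d\|v\|_\cE$. Also $\|\Xi''\|_2\la\eps_1\|v\|_\cE$ by \eqref{Xi}. Therefore $Jv=\Pi(\Xi\bu')$ satisfies
\begin{equation}\label{J}
\|Jv\|_{H^2\times H^1}\la\eps_1^2\|v\|_\cE .
\end{equation}

\emph{Step 2: the approximate solution.} Suppose that $\p_tv=Lv+\sigma$, where $\sigma$ also has spectrum in $[-2,0]$. By \eqref{eq} and \eqref{law}, $\p_t\Xi=\beta(\bu,v)+\Xi(\bF,v)+\Xi(\bu,\sigma)$. It follows that
\[
(\p_t-L-K)(v-Jv)=\sigma-J\sigma-\mathcal Rv,
\]
where
\[
\mathcal Rv=\big\{Kv+\Pi(\beta(\bu,v)\bu')\big\}-KJv+\Pi\big[\Xi(\bF,v)\bu'+\Xi\bF'+(0,i\Xi'\tW')\big].
\]
By \eqref{K}, \eqref{F} and Step 1,
\[
\|\mathcal Rv\|_{H^1\times L^2}\la d^2\|v\|_\cE .
\]
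Let $\mu=T^{-C_1\eta}$, and define $\sigma$ in terms of $v$ by
\[
\sigma=P_{\le\mu}(J\sigma+\mathcal Rv).
\]
We have $\|P_{\le\mu}g\|_\cE\lesssim\mu^{1/2}\|g\|_2$. So, if $C_1$ is large, \eqref{J} shows that this equation is solved by contraction, and $\|\sigma\|_\cE\lesssim\eps_1^2T^{-1-\eta}\|v\|_\cE$. Thus $\p_tv=Lv+\sigma$ is a linear ordinary differential equation on the $L^2$ functions with spectrum in $[-2,0]$. The flow of $L$ preserves a norm equivalent to $\|\cdot\|_\cE$, so Gronwall's inequality gives $\|v(t)\|_\cE\lesssim\|v(0)\|_\cE$. The error is
\[
\mathcal S=(\p_t-L-K)(v-Jv)=-(I-P_{\le\mu})(J\sigma+\mathcal Rv).
\]
Its spectrum avoids $(-\mu,\mu)$, and therefore
\begin{equation}\label{S}
\|\mathcal S\|_{H^1\times L^2}+\|\mathcal S_2\|_{\dot H^{-1/4}}\la T^{-1}\|v(0)\|_\cE .
\end{equation}

\emph{Step 3: the initial data.} In this paragraph $t=0$, and we work in the variable $\alpha$. Apply Lemma \ref{loc} to $\W_0$ and $\Lambda R_0$, with $\rho_0=\infty$ and $M\approx\eps$. By \eqref{N}, $N(1-\frac1{2\theta})>\frac74$. Hence $\||\alpha|^{1/2}\p_\alpha\W_0\|_2\lesssim\eps$ and
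\[
\||\alpha|^{1/2}\p_\alpha^jP_\lambda R_0\|_2\lesssim\eps\lambda^{j-1}\min(1,\lambda^{-7/4}),\qquad j=1,2 .
\]
Since $w_0(0)=0$, we have $|w_0|\le n|\alpha|^{1/2}$. So \eqref{dot} gives $\|\dot W'\|_2\lesssim n$. The function $\tilde w=\Re w_0/\kappa_\alpha$ satisfies $|\tilde w|\lesssim n|\alpha|^{1/2}$ and $\|\tilde w_\alpha\|_2\lesssim n$. Interpolating between $L^2$ and $\dot H^1$, we find
\[
\|\tilde w\,\p_\alpha P_\lambda R_0\|_{\dot H^{1/2}}\lesssim n\eps\lambda^{1/2}\min(1,\lambda^{-7/4}).
\]
Summing over $\lambda$ gives $\|\dot R\|_{\dot H^{1/2}}\lesssim n$. Finally, $\|\dot B\|_2\lesssim n$ by \eqref{Bdot}.

Thus $g^0=\cM\zeta(0)=(\Pi\dot W,\Pi\dot B-\Pi\dot R)$ satisfies
\[
\|P_{\le1}g^0\|_\cE+\|(I-P_{\le1})g^0\|_{H^1\times L^2}\lesssim n .
\]
Define $v(0)$ by the contraction $v(0)=P_{\le1}(g^0+Jv(0))$. Then $\|v(0)\|_\cE\lesssim n$.

\emph{Step 4: the remainder.} Let $\zeta^*=\zeta-\cM^{-1}(v-Jv)$, and let $(w^*,r^*)$ be its good unknown. By \eqref{chain},
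\[
(\p_t-\mathcal L)\zeta^*=-\cM^{-1}\mathcal S,\qquad\cM\zeta^*(0)=(I-P_{\le1})(g^0+Jv(0)).
\]
By \eqref{conv} and \eqref{S}, in terms of the good unknown the data are $O(n)$ in $\dot H^{1/4}\times\dot H^{3/4}$, and the source has norm $\la n/T$ there.

The solution $(w^*,r^*)$ does belong to this space. Indeed $\zeta^*\in H^\infty$, and $Q_\alpha=R(1+\W)$ obeys the conservation law $\p_tQ_\alpha=\p_\alpha(iW-bQ_\alpha+\bar P|R|^2)$ at fixed $\alpha$, see \cite{HIT}. So its variation $r^*_\alpha+(Rw^*)_\alpha$ stays in $\dot H^{-1/4}$.

Theorem \ref{known}(ii) and Duhamel's formula now give $\|w^*\|_{\dot H^{1/4}}\la n$. Hence, by \eqref{conv} and \eqref{J},
\[
\|(\cM\zeta)_1-v_1\|_{\dot H^{1/4}}\la n .
\]
Since $\|v_1'\|_2\lesssim n$ and $\lambda^{3/4}\le\lambda^{1/2}+\lambda$, the proposition follows.
\end{proof}

\subsection{Estimate of the rescaled solution}
We prove \eqref{f2}. Let $\bz\in\mathcal B$ and $0\le s\le1/2$. Since $\|\bz^s\|_{\mathcal W}\le e^s\|\bz\|_{\mathcal W}$, the segment from $\bz$ to $e^{-s}\bz^s$ lies in $\mathcal B$. Its length in $\cH^0$ is $O(\eps s^\theta)$. The segment from $e^{-s}\bz^s$ to $\bz^s$ is the rescaling of the segment from $e^{-s}\bz$ to $\bz$, which lies in $\mathcal B$ and has length $O(\eps s)$.

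The change of variables $\alpha\mapsto\kappa$ commutes with \eqref{scaling}. So the profiles for the datum $\bz^s$ are $f_\pm(e^{-s}t,e^{-2s}\kappa)$. Put $\phi_\pm(t)=\widetilde P_\lambda\big(f_\pm(e^{-s}t,e^{-2s}\cdot)-f_\pm(t)\big)$. Integrating Proposition \ref{lip} along the two segments, and using $U_++U_-=2|D|\tW$, we get
\[
\|e^{-it\Lambda}\phi_+(t)+e^{it\Lambda}\phi_-(t)\|_2\lesssim\eps\ell_\lambda s^\theta .
\]
Use this at the times $t$ and $t'=t-\frac12\lambda^{-1/2}\ge t/2$. By \eqref{F}, $\|\phi_\pm(t')-\phi_\pm(t)\|_2\lesssim\eps\ell_\lambda/\tau$. We obtain a $2\times2$ linear system for $\widehat\phi_\pm(t,\xi)$. Its determinant has modulus $2\sin\big(\frac12|\xi/\lambda|^{1/2}\big)\gtrsim1$. Thus $\|\phi_\pm(t)\|_2\lesssim\eps\ell_\lambda(s^\theta+\tau^{-1})$. By \eqref{F} again, replacing the time $e^{-s}t$ by $t$ costs $O(\eps\ell_\lambda s)$. This proves \eqref{f2} and completes the proof of Proposition \ref{p1}.

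\section{Improved dispersion estimate}\label{s4}
Let $m_\lambda=\min(1,\lambda^{3/4-k})$ and $\varsigma=\theta-1/2$. Our goal is
\begin{equation}\label{goal}
\|P_\lambda U_\pm(t)\|_\infty\lesssim\eps T^{-1/2}\lambda^{1/4}m_\lambda .
\end{equation}

We first check that this implies Proposition \ref{p2}. It gives $\|(\tW,\tV)\|_X\lesssim\eps T^{-1/2}$, so it remains to bound $\bar\Pi W$ and $R+\tV$. By Lemma \ref{sizes}, their increments over a distance $h$ are
\[
\la\eps\min(|h|T^{-1},|h|^{1/2}T^{-1/2})\quad\text{and}\quad\la\eps\min(|h|T^{-1},T^{-1/2}),
\]
respectively. Hence $[\bar\Pi W]_{3/4}+[R+\tV]_{1/4}\la\eps T^{-5/8}$. By Lemma \ref{sizes} and \eqref{HN}, we also have
\[
\|P_\lambda\bar\Pi W'\|_\infty\la\eps\min(T^{-1},\lambda^{1/2-N}),\qquad\|P_\lambda(R'+\tV')\|_\infty\la\eps\min(T^{-1},\lambda^{1-N}).
\]
Since $N>2k-1/2$, interpolation bounds the $C^{k-1}$ and $C^{k-3/2}$ norms by $C\eps T^{-1/2}$.

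\subsection{Set-up of the $Z$-norm estimate}
For $t\le1$, \eqref{goal} follows from \eqref{f1} and Bernstein's inequality. So let $t\ge1$. By van der Corput's lemma, the kernel $H^\pm_\lambda$ of $e^{\mp it\Lambda}\widetilde P_\lambda\Pi$ is $O(t^{-1/2}\lambda^{3/4})$.

If $\tau\ge1$, Lemma \ref{loc} applies to $f_\pm$ with $\rho_0=\tau$ and $M\approx\eps\ell_\lambda$. Use the kernel bound for the part of $P_\lambda f_\pm$ in $|\kappa|\le\tau/\lambda$, and Bernstein's inequality for the rest. If $\tau\le1$, use only Bernstein's inequality. In both cases,
\begin{equation}\label{rough}
\|P_\lambda U_\pm\|_\infty\lesssim t^{-1/2}\lambda^{1/4}M_\lambda,\qquad M_\lambda=(\eps\ell_\lambda)^{\frac1{2\theta}}\|P_\lambda f_\pm\|_2^{1-\frac1{2\theta}} .
\end{equation}
By \eqref{f1}, $M_\lambda\lesssim\eps\ell_\lambda$. For $\lambda\ge1$ we also have $M_\lambda\la\eps m_\lambda\lambda^{-\gamma}$, where $\gamma>0$ is the difference of the two sides of \eqref{N}. So there is $\delta=C\eta$ such that
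\begin{equation}\label{M}
M_\lambda\la\eps m_\lambda\ \text{ for all }\lambda,\qquad M_\lambda\lesssim\eps m_\lambda\ \text{ if }\lambda\le T^{-\delta}\text{ or }\lambda\ge T^\delta .
\end{equation}
It remains to prove \eqref{goal} for $T^{-\delta}<\lambda<T^\delta$.

Fix $\nu>0$ small depending only on $\theta$. We may assume that $C\eta\le\nu$ for all the constants $C$ that occur. For $T^{-\nu}\le\lambda\le T^\nu$, define
\[
\Phi^\pm_\lambda(t,\xi)=\int_{|y|\le T^{1/8}}e^{-iy\xi}P_\lambda f_\pm(t,y)\,dy .
\]
Lemma \ref{loc} gives
\begin{equation}\label{Phi}
|\Phi^\pm_\lambda|\lesssim\lambda^{-1/2}M_\lambda .
\end{equation}
The $Z$-norm that we shall bound is $\sup_{\lambda,\xi}\lambda^{1/2}m_\lambda^{-1}|\Phi_\lambda^\pm(t,\xi)|$.

For $x\ne0$, put $\omega_x=t/(2x)$ and $\xi_x=-\omega_x^2$. Let $h^\pm_\lambda(x)=H^\pm_\lambda(x)$ if $\pm x<0$ and $\lambda/16\le|\xi_x|\le16\lambda$. Otherwise let $h_\lambda^\pm(x)=0$.

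\begin{lemma}\label{stat}
For $T^{-\nu}\le\lambda\le T^\nu$, $|h|\le T^{1/8}$ and $j\in\{0,\frac12,1\}$,
\[
|D|^jP_\lambda U_\pm(t,x-h)=|\xi_x|^je^{-i\xi_xh}h^\pm_\lambda(x)\Phi^\pm_\lambda(t,\xi_x)+O(\eps T^{-1/2-\varsigma/16}).
\]
\end{lemma}

\begin{proof}
The left side is the convolution of $|D|^jH^\pm_\lambda$ with $P_\lambda f_\pm$. By Lemma \ref{loc}, the part of $P_\lambda f_\pm$ in $T^{1/8}<|y|\le\tau/\lambda$ has $L^1$ norm $O(\eps T^{C\nu-\varsigma/8})$. The part in $|y|>\tau/\lambda$ has $L^2$ norm $O(\eps T^{C\nu-\theta})$. Both give acceptable errors when $\nu$ is small. For the remaining part it suffices to show that, for $|y|\le2T^{1/8}$,
\[
|D|^jH_\lambda^\pm(x-y)=|\xi_x|^je^{-i\xi_xy}h_\lambda^\pm(x)+O(T^{-3/4+C\nu}).
\]
The difference is an oscillatory integral over $\xi\approx-\lambda$ with phase $x\xi\mp t|\xi|^{1/2}$. In the first case of the definition of $h^\pm_\lambda$, its amplitude contains the factor $|\xi|^je^{-i\xi y}-|\xi_x|^je^{-i\xi_xy}$, which vanishes at the stationary point $\xi_x$. In the second case there is no stationary point nearby. In either case one integration by parts gives $O(T^{C\nu}(1+y^2)/t)$.
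\end{proof}

\subsection{Estimate of the cubic terms}

\begin{lemma}\label{null}
There is $c>0$ such that, for $t\ge1$,
\begin{gather*}
\|A-1\|_\infty+\|B'\|_\infty+\|(|W'|^2)'\|_\infty\lesssim\eps_1^2T^{-1-c},\\
\|G-\Pi(i|W'|^2W')\|_2\lesssim\eps_1^3T^{-1-c}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix $x\ne0$ and write $\xi=\xi_x$, $\omega=\omega_x$. We have $\tW'=-\frac i2(U_++U_-)$ and $\tV'=-\frac12\Lambda(U_+-U_-)$. Sum Lemma \ref{stat} over $T^{-\nu}\le\lambda\le T^\nu$, and use \eqref{rough} and $k>2$ for the other frequencies. By Lemma \ref{sizes} we can then replace $(\tW',\tW'',-\tV')$ by $(W',W'',R')$. We find $z\in\mathbb C$ such that
\begin{equation}\label{pw}
(W',W'',R')(x-h)=(1,i\xi,-i\omega)\,ze^{-i\xi h}+O(\eps T^{-1/2-c_1}),\qquad|h|\le T^{1/8}.
\end{equation}
Moreover $|z|\la\eps T^{-1/2}\min(|\xi|^{1/4},|\xi|^{1-k})$ by \eqref{M} and \eqref{Phi}.

We claim that $a$, $\sa(R,Y)$ and $\Gamma$ may be computed at $x$ with $\alpha=\kappa$ and with the plane waves
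\[
Y(x-h)=ze^{-i\xi h},\qquad R(x-h)=\omega^{-1}ze^{-i\xi h}.
\]
Indeed, $\alpha'=1+O(d)$, and $Y-W'=O(d^2)$ in $W^{1,\infty}$. For both the true functions and the plane waves, the increments of $R$ and $Y$ are $\la d\min(|h|,|h|^{1/4})$. So the region $|h|>H$ contributes at most $H^{-1/2}$ times the natural size, which is $d^2$ or $d^3$. In the region $|h|\le H$ we integrate \eqref{pw} in $h$, and the error is at most $HT^{-c_1}$ times that size. Both statements hold up to a factor $T^{C\eta}$. We take $H=T^{c_1/4}$.

Now $\int(1-\cos\xi h)h^{-2}dh=\pi|\xi|$ gives
\[
\int\frac{|1-e^{-i\xi h}|^2}{h^2}dh=2\pi|\xi|,\quad\int\frac{(1-e^{-i\xi h})^2e^{i\xi h}}{h^2}dh=-2\pi|\xi|,\quad\int\frac{|1-e^{-i\xi h}|^2e^{-i\xi h}}{h^2}dh=0 .
\]
Since $|\xi|=\omega^2$, the plane wave values are
\[
a=|z|^2=|Y|^2,\qquad\sa(R,Y)=\omega|z|^2=iR_\alpha\bar Y,\qquad\Gamma=i|z|^2z,\qquad\Re(W''\bar W')=0 .
\]
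Thus $A-1$, $(|W'|^2)'$ and $R_\alpha\bar Y+i\sa(R,Y)$ are $O(\eps_1^2T^{-1-c_2})$ in $L^\infty$. By \eqref{Bprime} and \eqref{BG}, the same holds for $B'$, with a smaller exponent.

Next, $\Gamma-i|W'|^2W'$ is $O(\eps_1^3T^{-3/2-c_2})$ in $L^\infty$. Its $L^1$ norm is $\lesssim d(\|R\|_{\dot H^{1/2}}^2+\|W'\|_2^2)\la\eps_1^2d$. Hence its $L^2$ norm is $O(\eps_1^3T^{-1-c})$. In \eqref{G}, the terms $\bar Y\Gamma$ and $E\Im\Gamma_1$ belong to $\cO^4$. The two terms containing $A-1$ are estimated by its $L^\infty$ bound, together with \eqref{E2} and $\|W'\|_2\la\eps_1$.
\end{proof}

\subsection{The $Z$-norm estimate}
Let $T^{-\delta}\le\lambda\le T^\delta$ at some time $t_1\ge1$, and let $t\in[t_1,2t_1]\cap[0,t^*]$. Powers of $\lambda$ are now absorbed by $\la$. Fix $\xi_0\in\mathbb R$, a real $\chi\in C_c^\infty$ with $\int\chi^2=2\pi$, and $\mathsf h=t_1^{-c_3}$, where $c_3$ is chosen below. Consider the self-adjoint multiplier
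\[
\mathfrak m=\chi\big((D-\xi_0)/\mathsf h\big)P_\lambda\Pi .
\]
The first moments of the kernels of $\Lambda\mathfrak m$ and $|D|\mathfrak m$ are $\la\mathsf h^{-1}$. So their commutators with a function $\phi$ have norm $\la\mathsf h^{-1}\|\phi'\|_\infty$ on $L^2$. Also $\Pi(iW')=\frac12(U_++U_-)$. From \eqref{eq}, \eqref{U} and Lemma \ref{null}, we get
\begin{equation}\label{loceq}
(\p_t\pm i\Lambda)\mathfrak mU_\pm=-B(\mathfrak mU_\pm)'\pm\frac i2|W'|^2\Lambda\mathfrak m(U_++U_-)+\mathsf r,\qquad\|\mathsf r\|_2\la\eps\mathsf h^{-1}T^{-1-c}.
\end{equation}

Take the real part of the scalar product with $\mathfrak mU_\pm$. After an integration by parts, the transport term is controlled by $\|B'\|_\infty$. The term $i|W'|^2\Lambda\mathfrak mU_\pm$ only contributes through the commutator of $|W'|^2$ with $\Lambda\widetilde P_\lambda$, which is controlled by $\|(|W'|^2)'\|_\infty$.

The cross term is at most $\|W'\|_2^2\,\|\Lambda\mathfrak mU_\mp\cdot\mathfrak mU_\pm\|_\infty$. The kernel of $\chi((D-\xi_0)/\mathsf h)$ decays rapidly on the scale $\mathsf h^{-1}$, and we take $c_3\le1/16$. Since $h^\pm_\lambda(x)=0$ for $\pm x>0$, Lemma \ref{stat} shows that at each point one of the two factors is $\la\eps T^{-1/2-\varsigma/16}$. The other is $\la\eps T^{-1/2}$. Altogether, after decreasing $c$,
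\[
\Big|\frac d{dt}\|\mathfrak mU_\pm\|_2^2\Big|\la\eps^2\mathsf h^{-1}T^{-1-c}.
\]

By Lemma \ref{loc}, $\|P_\lambda f_\pm\|_{L^2(|y|\ge\rho)}\la\eps\rho^{-\theta}$ for $1\le\rho\le T^{1/8}$. Hence
\[
\|\widehat{P_\lambda f_\pm}-\Phi^\pm_\lambda\|_2\la\eps T^{-\theta/8},\qquad|\Phi^\pm_\lambda(\xi)-\Phi^\pm_\lambda(\xi_0)|\la\eps|\xi-\xi_0|^\varsigma .
\]
Therefore, by Plancherel's theorem,
\[
\Big|\mathsf h^{-1}\|\mathfrak mU_\pm\|_2^2-|\Phi^\pm_\lambda(t,\xi_0)|^2\Big|\la\eps^2\big(\mathsf h^\varsigma+\mathsf h^{-1}T^{-\theta/8}\big).
\]
Choosing $c_3=\min(c/4,\theta/16)$, we conclude that
\begin{equation}\label{cauchy}
\big||\Phi^\pm_\lambda(t,\xi_0)|^2-|\Phi^\pm_\lambda(t_1,\xi_0)|^2\big|\lesssim\eps^2t_1^{-c_4},\qquad t_1\le t\le2t_1 .
\end{equation}

Let $t_\lambda\ge1$ be the first time at which $T^{-\delta}\le\lambda\le T^\delta$. Then $t_\lambda^\delta\approx\max(\lambda,\lambda^{-1})$. At that time $|\Phi_\lambda^\pm|\lesssim\eps\lambda^{-1/2}m_\lambda$, by \eqref{M} and \eqref{Phi}. Sum \eqref{cauchy} over the dyadic intervals after $t_\lambda$. Since $\delta$ is small, $t_\lambda^{-c_4}\lesssim\lambda^{-1}m_\lambda^2$. So we obtain
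\[
|\Phi^\pm_\lambda(t,\xi)|\lesssim\eps\lambda^{-1/2}m_\lambda\qquad(t_\lambda\le t\le t^*).
\]
Now Lemma \ref{stat} with $j=h=0$ gives \eqref{goal}, because $T^{-\varsigma/16}\lesssim\lambda^{1/4}m_\lambda$ for $T^{-\delta}\le\lambda\le T^\delta$. This proves Proposition \ref{p2}.

\appendix
\section{Remainder estimates}\label{sA}

\subsection{Kernel bounds}
For a function $f$, write
\[
\underline f=f(\kappa-h),\qquad\Delta f=f(\kappa)-\underline f,\qquad\langle f\rangle=|\underline f|+\int_0^1|f(\kappa-sh)|\,ds .
\]
By the inequalities of Minkowski and Hardy, $\sup_h\|\langle f\rangle\|_{L^r_\kappa}\lesssim\|f\|_r$ and $\sup_\kappa\|\langle f\rangle\|_{L^2_h}\lesssim\|f\|_2$. Hence
\begin{equation}\label{K1}
\int\frac{|\Delta f|}{|h|}\langle g\rangle\,dh\lesssim\fD f\,\|g\|_2 .
\end{equation}
By \eqref{boot},
\begin{equation}\label{incr}
|\Delta R|+|\Delta Y|\lesssim d\min(|h|,|h|^{1/4}),\qquad\|\fD R\|_\infty+\|\fD Y\|_\infty\lesssim d .
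\end{equation}
Summing over the frequencies between $T^{-20}$ and $T^{20}$, and using Bernstein's inequality for the others, we get
\begin{equation}\label{BG}
\|\Pi f\|_\infty\lesssim\log(2T)\|f\|_\infty+T^{-10}\|f\|_{H^1}.
\end{equation}

Let $\mathsf j=\Delta\alpha/h$ and $\mathsf k=\underline{\alpha'}/\mathsf j-1$. Then $\mathsf k/h=\p_h\log\mathsf j$ has integral zero in $h$, and
\begin{equation}\label{Ek}
Ef=\frac1{2\pi i}\int\mathsf k\,\underline f\,\frac{dh}h=-\frac1{2\pi i}\int\mathsf k\,\Delta f\,\frac{dh}h .
\end{equation}
As $\mathsf j$ is an average of $\alpha'=1-2\Re W'$,
\[
|\mathsf k|\lesssim\min\big(\langle W'\rangle,|h|\langle W''\rangle\big),\qquad|\dot{\mathsf k}|\lesssim\min\big(\langle\dot W'\rangle,|h|(\langle\dot W'\rangle+\langle\dot W''\rangle)\big).
\]
For $|h|\le T^{40}$ we use the inequalities of Minkowski and H\"older, and lose a logarithm. For larger $h$, note that $\int_{|h|\approx H}\langle g\rangle|\underline f|\,dh/|h|$ is $O(\|g\|_2\|f\|_2)$ in $L^1$ and $O(H^{-1}\|g\|_2\|f\|_2)$ in $L^\infty$. So this region contributes $O(T^{-10}\|g\|_2\|f\|_2)$ in $L^r$ for $r\ge4/3$. With $|\!|\!|f|\!|\!|=\|f\|_\infty+T^{-9}\|f\|_2$, we obtain
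\begin{gather}
\|Ef\|_2\la d\|f\|_2,\qquad\|Ef\|_{4/3}\la\eps_1\|f\|_2,\label{E1}\\
\|Ef\|_\infty\la d\,|\!|\!|f|\!|\!|,\qquad\|Ef\|_2\la\eps_1|\!|\!|f|\!|\!|,\qquad\|\dot Ef\|_2\la\|\zeta\|_*|\!|\!|f|\!|\!| .\label{E2}
\end{gather}
The identity $\p_\kappa P=\alpha'P(\alpha')^{-1}\p_\kappa$ and \eqref{E1} also give $\|Ef\|_{H^1}\la d\|f\|_{H^1}$.

\subsection{Proof of Lemma \ref{sizes}}
Part (a) follows from the Leibniz rule, \eqref{BG}, \eqref{E1} and \eqref{E2}.

For (b), we have $W',W'',R'\in\cO^1$ by \eqref{boot} and the definition of $\|\zeta\|_*$. Hence $Y,\W,\W_\alpha,R_\alpha\in\cO^1$. Next,
\[
\sa(f,g)=\frac1{2\pi}\int\frac{\Delta f\,\overline{\Delta g}}{h^2}\,\frac{\underline{\alpha'}}{\mathsf j^2}\,dh,\qquad|\sa(f,g)|\lesssim\fD f\,\fD g .
\]
Let $f,g\in\{R,Y\}$. The $L^\infty$ and $L^2$ bounds required for $\cO^2$ follow from \eqref{incr}. When the variation falls on $f$ or $g$, the $L^2$ norm is $\lesssim d(\|\dot R\|_{\dot H^{1/2}}+\|\dot Y\|_{\dot H^{1/2}})$. When it falls on $\underline{\alpha'}/\mathsf j^2$, it produces a factor $O(\langle\dot W'\rangle)$. The $L^2$ norm is then at most
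\[
Cd^2\|\dot W'\|_2\int\min(1,|h|^{-3/2})\,dh .
\]
So $a$, $\sa(R,Y)$ and $A-1$ belong to $\cO^2$. The same computation with one more factor $\underline Y$ gives $\Gamma\in\cO^3$, and then $G\in\cO^3$ by (a). By \eqref{aid},
\begin{equation}\label{Bprime}
B'=2\alpha'\Re P\big[R_\alpha\bar Y+i\sa(R,Y)\big]\in\cO^2 .
\end{equation}
If $f$ is holomorphic, then $\bar\Pi f=Ef$. The functions $W',W'',R'$ differ from the holomorphic functions $\W,\W_\alpha,R_\alpha$ by elements of $\cO^2$. So their images under $\bar\Pi$ are in $\cO^2$. Finally,
\begin{equation}\label{RV}
R+\tV=ER+\Pi B,\qquad R'+\tV'=\bar\Pi R'+\Pi B'\in\cO^2 .
\end{equation}

For (c), write
\begin{equation}\label{bker}
P[R\bar Y]=-\frac1{2\pi i}\int\frac{\Delta R}h\,\big(\underline{\bar W'}+\mathsf n\big)\,dh,\qquad\mathsf n=\underline{\bar Y\alpha'}/\mathsf j-\underline{\bar W'} .
\end{equation}
Here $|\mathsf n|\lesssim d\langle W'\rangle$ and $|\dot{\mathsf n}|\lesssim d\langle\dot W'\rangle$. Applying \eqref{K1} to \eqref{bker} and to the second formula in \eqref{Ek}, we get $\|B\|_2\la\eps_1^2$, $\|ER\|_\infty\la\eps_1d$ and
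\begin{equation}\label{Bdot}
\|\dot B\|_2+\|(ER)^{\displaystyle\cdot}\|_2\lesssim\|\dot R\|_{\dot H^{1/2}}\|W'\|_2+\|R\|_{\dot H^{1/2}}\|\dot W'\|_2 .
\end{equation}
To bound $B$ in $L^\infty$ we work in the variable $\alpha$. The bounds for $[W]_{3/4}$ and $[R]_{1/4}$ give $\|P_{\le\lambda}\W\|_\infty\lesssim d\lambda^{1/4}$ and $\|P_\lambda R\|_\infty\lesssim d\lambda^{-1/4}$. Since $Y=\W(1-Y)$ and both factors have nonpositive spectrum,
\[
P_{\le\lambda}Y=P_{\le\lambda}\big[(1-Y)P_{\le8\lambda}\W\big]=O\big(d\min(1,\lambda^{1/4})\big).
\]
Only the products $P_{\lambda'}R\cdot\overline{P_{\le8\lambda'}Y}$ with $\lambda'\gtrsim\lambda$ contribute to $P_\lambda P[R\bar Y]$. Each of them is $O(d^2\min(1,\lambda'^{-1/4}))$. Sum over $T^{-20}\le\lambda\le T^{20}$, and use the $H^1$ bound for the other $\lambda$. This gives $\|B\|_\infty\la d^2$. Now (c) follows from \eqref{BG} and \eqref{RV}. \qed

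\medskip
As a consequence of Lemma \ref{sizes} and \eqref{incr},
\begin{equation}\label{Du}
\|\tW'\|_{W^{1,\infty}}+\|\tV'\|_\infty+\|\fD\tW'\|_\infty+\|\fD\tV\|_\infty\la d .
\end{equation}

\subsection{Proof of Lemma \ref{lin}}
The variation of $Y$ at fixed $\alpha$ is $(1-Y)^2w_\alpha$. By \eqref{dot} and \eqref{aid}, the components of $g=\cM\zeta$ are
\begin{align*}
g_1&=w-Ew-2\Pi(W'\Re w),\\
g_2&=-\varrho+E\varrho+2\Pi\Re P[\varrho\bar Y]+2\Pi\big\{\Re P[i(1-\bar Y)^2\sa(R,w)]-V'\Re w\big\}.
\end{align*}
This system is triangular. Its diagonal entries are small perturbations of $I$ on $H^1$ and of $-I$ on $L^2$, and the term in braces is $\la d\|w\|_{H^1}$ in $L^2$. So $\cM$ is injective, and $\|\zeta\|_{H^1\times L^2}\lesssim\|g\|_{H^1\times L^2}$. The composition $\cM P$ is a small perturbation of $\operatorname{diag}(I,-I)$ on the range of $\Pi$, so $\cM$ is onto. Its inverse preserves $H^\infty$, since the iterated commutators of $\p_\kappa$ with the diagonal entries are bounded on $L^2$.

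By \eqref{E1} and H\"older's inequality, every term of $g_2$ except $-\varrho$ has $L^{4/3}$ norm $\la\|\zeta\|_{H^1\times L^2}$. Here we use $|\sa(R,w)|\lesssim a^{1/2}\fD w$ and $\|Y\|_4+\|V'\|_4+\|a^{1/2}\|_4\la1$. By \eqref{r}, the same bound holds for $r_\alpha+\kappa_\alpha g_2$. Now $L^{4/3}\subset\dot H^{-1/4}$. Also $\dot H^{1/4}$ is invariant under bi-Lipschitz changes of variables, so by duality $\|\kappa_\alpha g_2\|_{\dot H^{-1/4}(d\alpha)}\lesssim\|g_2\|_{\dot H^{-1/4}(d\kappa)}$. This proves the first estimate in \eqref{conv}. The second follows from \eqref{dot}, because $W'\in H^1$ is a multiplier of $\dot H^{1/4}$.

We turn to \eqref{K}. By Lemma \ref{sizes},
\begin{equation}\label{close}
\|\dot W'-g_1'\|_{H^1}+\|\dot R'+g_2'\|_2\la d\|\zeta\|_*,\qquad\|\dot R+g_2\|_2\la\eps_1\|\zeta\|_* .
\end{equation}
Hence $\|\dot R+g_2\|_{\dot H^{1/2}}\la\eps_1T^{-1/4}\|\zeta\|_*$, and it follows that $\|\zeta\|_*\lesssim\|g\|_*$.

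In this paragraph ``error'' means a term that is $\la d\|g\|_*$ in $L^2$. By \eqref{bker} and \eqref{K1}, up to an error,
\[
\dot B=2\Re\big([\Pi,\dot R]\bar W'+[\Pi,R]\overline{\dot W'}\big).
\]
We make four replacements in turn.
\begin{enumerate}
\item Replace $\dot R$ by $-g_2$. The difference is in $L^2$ by \eqref{close}, while $W'$ and $\Pi\bar W'$ are $\la d$ in $L^\infty$.
\item Replace $W'$ by $\tW'$, using \eqref{K1} and $\|\bar\Pi W'\|_2\la d$.
\item Replace $R$ by $-\tV$, using $\|R+\tV\|_\infty\la d$.
\item Replace $\dot W'$ by $g_1'$, using \eqref{K1} and \eqref{close}.
\end{enumerate}
Each produces an error, so $\dot B-\beta$ is an error, where $\beta=\beta(\bu,g)$.

By \eqref{aid} in the variable $\kappa$,
\begin{align*}
\beta&=-2\Re\Pi\big[g_2\overline{\tW'}+i\sa_0(\tV,g_1)\big],\\
\beta'&=-2\Re\Pi\big[g_2'\overline{\tW'}+\tV'\bar g_1'+i\sa_0(g_2,\tW')+i\sa_0(\tV,g_1')\big].
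\end{align*}
So \eqref{Du} gives $\|\beta\|_2\la d\|g\|_{H^1\times L^2}$ and $\|\beta'\|_2\la d\|g\|_*$. Since $B'\in\cO^2$, we conclude that $\|\dot B-\beta\|_{H^1}\la d\|g\|_*$. Finally,
\[
Kg+\Pi(\beta\bu')=(0,\dot G)-\Pi\big[B(\dot W',\dot V')+(\dot B-\beta)\bu'+\dot B(\bar\Pi W',\bar\Pi V')\big].
\]
By Lemma \ref{sizes} and \eqref{Du}, each term on the right is $\la d^2\|g\|_*$ in $H^1\times L^2$. This is the first estimate in \eqref{K}. The second follows from it and from the bounds for $\beta$. \qed

\section{General data and optimality}\label{sB}

\subsection{General data}
Let $\|\bz\|_{\mathcal W}\le\eps$. In this appendix we work in the variable $\alpha$. Apply $P_{\le n}-P_{\le1/n}$ to $(\W_0,\Lambda R_0)$. Under a dilation by $e^{2s}$ this multiplier changes by $O(s)$, so the norm \eqref{norm} grows at most by a constant factor. Next, average the rescalings \eqref{scaling} of the result over $0<s<1/n$ against a smooth probability density. This gives data $(W_{0,n},R_{0,n})$ with Fourier transforms in $C_c^\infty(-\infty,0)$. Finally, subtract $W_{0,n}(0)\varphi(\alpha/\rho)$ from $W_{0,n}$, where $\widehat\varphi\in C_c^\infty(-\infty,0)$ and $\varphi(0)=1$. The norm of this correction is $O(|W_{0,n}(0)|\rho^{-1/2})$, which is as small as we wish for large $\rho$. We obtain regular data $\bz_n$ with $\|\bz_n\|_{\mathcal W}\lesssim\eps$ and $\|\bz_n-\bz\|_{\cH^N}\to0$.

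The corresponding solutions satisfy \eqref{growth} and \eqref{decay} uniformly in $n$. For a constant $\mathsf c$, the system for $(\W,R)$ is invariant under
\[
(\W,R)\mapsto(\W,R+\mathsf c)(t,\alpha-2t\Re\mathsf c).
\]
We use this to arrange $R_n(0,0)=R_0(0)$. Then the data converge locally uniformly. The quantities $D_tR_n$, $\p_\alpha R_n$, $\p_\alpha b_n$ and $b_n-2\Re R_n$ are uniformly bounded on bounded time intervals. So $(\W_n,R_n)$ is locally bounded and equicontinuous, and a subsequence converges locally uniformly.

In the integrals defining $a$ and $b$, the region $|\alpha-\beta|>H$ contributes $O(H^{-1/4})$ uniformly in $n$. This follows from the bounds for $[R_n]_{1/4}$ and $\|Y_n\|_2$. Hence the limit solves the system. The estimates \eqref{growth} and \eqref{decay} pass to the limit by lower semicontinuity. This completes the proof of Theorem \ref{main}.

\subsection{Proof of Proposition \ref{optimal}}
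Suppose that \eqref{decay} holds. Apply it to $\eps\bz$, with $\bz$ a fixed Schwartz datum, and let $\eps\to0$. Then the same estimate holds for the linear system $W_t=-R$, $R_t=iW_\alpha$. Take $R_0=-i\Lambda W_0$, so that $W=e^{it\Lambda}W_0$.

Let $\theta\le1/2$, and let $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. Put
\[
\widehat W_0(\xi)=\sum_{j=2}^{J+1}\chi(2^j(\xi+1)).
\]
The $j$-th term contributes $O(\min(2^{-j/2},2^{j/2}s))$ to $\|\bz^s-\bz\|_{\cH^0}$. So $\|\bz\|_{\mathcal W}\lesssim1$ uniformly in $J$. By stationary phase, $t^{1/2}|\W(t,t/2)|$ tends to a positive multiple of $\widehat W_0(-1)=J$. This is a contradiction for large $J$.

For the second claim, take $W_0=\lambda^{-1/2-\sigma}\varphi(\lambda\alpha)$ with $\varphi$ as above and $\lambda\le1$. Then $\||D|^\sigma\bz\|_{\mathcal W}\lesssim1$. At $t=\lambda^{-1/2}$ we have $t^{1/2}[W(t)]_{3/4}\approx\lambda^{-\sigma}$, which is unbounded as $\lambda\to0$. \qed

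\end{document}
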